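\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\bw}{\mathbf w}
\newcommand{\bu}{\mathbf u}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Wandering domains for elementary functions in the class $\B$]{Wandering domains for elementary functions in the Eremenko-Lyubich class}
\author{Claude}
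\date{Autonomous unpublished manuscript}

\begin{abstract}
The known entire functions with oscillating wandering domains, including those in the class $\B$, are made for the purpose by approximation or quasiconformal surgery, using infinitely many free parameters. We show that such domains already occur in one-parameter families of classical functions. The function $e^{-z^2}\sin\pi z+a$ is in the class $\B$, has only simple critical points, and has no wandering domains when $a$ is real. We prove that it has an oscillating wandering domain for a set of complex parameters $a$ of Hausdorff dimension two. The same conclusion holds for $\Gamma+a$ and $\xi+a$, where $\Gamma$ is Euler's function and $\xi$ is Riemann's, and there is an elementary example of order $1/2$. These results follow from a general criterion under which the parameters with a wandering domain are dense in the activity locus of a limit of critical values.
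\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a transcendental entire or meromorphic function. The \textit{Fatou set} $F(f)$ is the largest open set on which the iterates $f^n$ are all defined and form a normal family, and its complement $J(f)$ is the \textit{Julia set}; see \cite{Ber93} for the basic theory. A component $U$ of $F(f)$ is a \textit{wandering domain} if the sets $f^n(U)$ lie in pairwise different components of $F(f)$. It is \textit{escaping} if $f^n\to\infty$ on $U$, and \textit{oscillating} if the orbits in $U$ accumulate both at $\infty$ and at a finite point. Rational maps have no wandering domains by Sullivan's theorem \cite{Sul85}. For entire functions, escaping examples go back to Baker \cite{Bak76} and oscillating ones to Eremenko and Lyubich \cite{EL87}. It was recently proved that there are no other types \cite{PRW26,DPU26,Ye26}.

For $f$ entire, let $S(f)$ be the closure of the set of its critical and finite asymptotic values. If $S(f)$ is finite, then $f$ has no wandering domains \cite{EL92,GK86}. The \textit{Eremenko-Lyubich class} $\B$ consists of the transcendental entire functions for which $S(f)$ is bounded. These have no escaping wandering domains \cite{EL92}, and Ye \cite{Ye26} showed that they have none at all when the accumulation points of $S(f)$ lie in $F(f)$. On the other hand, Bishop \cite{Bis15} used quasiconformal folding to produce an oscillating wandering domain in the class $\B$, and Mart\'i-Pete and Shishikura \cite{MS18} obtained examples of finite order by surgery on $2\cosh z$. See \cite{FJL19,ERS20} for further constructions of oscillating wandering domains.

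In all these works the function is built around the desired dynamics. In \cite{Bis15,MS18}, one creates critical points of larger and larger multiplicity and then moves their critical values independently of each other. This leaves open whether the phenomenon can occur for the functions that one meets in analysis. Escaping wandering domains do occur for maps as simple as $z+2\pi\sin z$ but, as Mihaljevi\'c-Brandt and Rempe-Gillen point out \cite[Section~1]{MR13}, all the explicit examples are escaping. To our knowledge, no explicit family of entire functions has been shown to contain a map with an oscillating wandering domain, whether in the class $\B$ or not. We prove the following.

\begin{thm}\label{thm:elementary}
For every $r>0$, the set of $a\in\C$ with $|a|<r$ for which the function
\[
z\mapsto e^{-z^2}\sin\pi z+a
\]
has an oscillating wandering domain has Hausdorff dimension $2$.
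\end{thm}

These functions belong to $\B$, have order $2$, and all their critical points are simple. For real $a$ they are real and bounded on $\R$ and have real singular values, so they have no wandering domains by \cite[Theorem~1.3]{MR13}. The particular formula is not important, as the next result shows.

\begin{thm}\label{thm:classical}
Let $f$ be Euler's function $\Gamma$ or Riemann's function $\xi$, which is in the class $\B$. Then $f+a$ has an oscillating wandering domain for a set of $a\in\C$ of Hausdorff dimension $2$. For the function
\begin{equation}\label{eq:half}
f(z)=\frac{\pi\sin(\pi z^{1/2})}{\sin(\pi z^{1/4})\sinh(\pi z^{1/4})}=\prod_{n\ \mathrm{not\ a\ square}}\Bigl(1-\frac{z}{n^2}\Bigr),
\end{equation}
which is in the class $\B$ and has order $1/2$, this set has positive Hausdorff dimension.
\end{thm}

Recall that $1/2$ is the least possible order in $\B$. Both theorems are instances of one criterion. We say that a meromorphic function $f$ has a \textit{logarithmic tract} if, for some $R>0$, it maps a component of $\{R<|f|<\infty\}$ onto $\{R<|w|<\infty\}$ as a universal covering. Every $f\in\B$ has one.

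\begin{dfn}[Admissible sequence]\label{dfn:adm}
Let $(c_n)_n$ be critical points of $f$ such that $\ell_n:=\log|c_n|$ increases to $+\infty$ and $v_n:=f(c_n)\in\C\setminus\{0\}$. We call $(c_n)_n$ \textit{admissible} if
\begin{enumerate}
\item[(A1)] $\limsup_{n\to\infty}\ell_{n+1}/\ell_n<2$;
\item[(A2)] $\ell_n^{-2}\log|v_{n-1}/v_n|\to+\infty$ as $n\to\infty$;
\item[(A3)] there is $A>0$ such that $|f(z)|\le|c_n|^A|v_n|$ for $|z-c_n|<|c_n|^{-A}$ and all large $n$.
\end{enumerate}
\end{dfn}

Nothing is required of the other critical points. Put $f_a:=f+a$. The critical values $a+v_n$ of $f_a$ converge to $a$, and we denote the orbit of this point by
\[
\varphi_n(a):=f_a^n(a).
\]
The \textit{activity locus} $\A(f)$ is the closed set of parameters that have no neighbourhood on which the functions $\varphi_n$ are all holomorphic and form a normal family. For $f(z)=z^2$ this would be the boundary of the Mandelbrot set. Let $\W(f)$ be the set of $a\in\A(f)$ for which $f_a$ has an oscillating wandering domain. Our main theorem is the following.

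\begin{thm}\label{thm:main}
Let $f$ be a transcendental entire or meromorphic function with a logarithmic tract and an admissible sequence. Then $\A(f)\ne\emptyset$, and $\dim_H(\W(f)\cap V)>0$ for every open set $V$ that meets $\A(f)$. In particular, $\W(f)$ is dense in $\A(f)$. If, in addition, $f$ has order $\rho\in(0,\infty)$ and
\begin{equation}\label{eq:min}
\min_{|z|=r}|f(z)|\le\exp\bigl(-r^{\rho-o(1)}\bigr)\quad\text{as } r\to\infty,
\end{equation}
then $\dim_H(\W(f)\cap V)=2$ for every such $V$.
\end{thm}

Let us describe the proof. As in \cite{Bis15,MS18}, we look for discs $D_n$ around the points $c_n$ such that an iterate of $f_a$ sends $D_n$ into $D_{n+1}$. By (A1), a simple critical point contracts enough for this, provided that the orbit of $a+v_n$ hits $c_{n+1}$ with an error bounded by a large negative power of $|c_n|$. The difficulty is that these are infinitely many conditions on a single number $a$.

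We keep the orbit of $a$ in a repelling Cantor set, so that the parameter is described by an infinite itinerary. The point $a+v_n$ shadows $a$ for a time comparable to $\log(1/|v_n|)$, and its position when the two orbits separate is determined by the \emph{derivative} along the orbit of $a$. Since the Cantor set is nonlinear, a block of $O(N^2)$ symbols suffices to prescribe this derivative, in modulus and argument, with relative error $e^{-N}$ (Lemma~\ref{lem:tuning}). The $n$-th condition needs $N$ comparable to $\ell_n$. By (A2), the blocks for different $n$ fit into disjoint parts of the itinerary, and most symbols remain free. The free symbols give the Hausdorff dimension.

The parameters are thus obtained as limits, not in closed form. We also note that (A2) requires the critical values to converge faster than any power of $|c_n|$, so our results say nothing about the family $(\sin z)/z+a$.

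Several ingredients come from earlier work. We use the logarithmic coordinates of \cite{EL92}, and systems of inverse branches in a logarithmic tract appear in \cite{BKZ09}. The transfer of a hyperbolic set to the parameter plane follows Shishikura \cite{Shi98}. Wandering domains formed by a chain of quadratic returns were found for surface diffeomorphisms by Colli and Vargas \cite{CV01} and Kiriki and Soma \cite{KS17}, and in finite-dimensional families of H\'enon maps by Berger and Biebler \cite{BB23}. The idea that nonlinearity produces small increments of a cocycle at every scale is familiar from Dolgopyat's work on mixing \cite{Dol98}. We do not use the results of these papers in the proofs.

\medskip
\noindent\textbf{Structure of the paper.} In Section~\ref{sec:setup} we construct inverse branches of the iterates of $f_a$, and in Section~\ref{sec:base} we choose the parameter near which we work. Section~\ref{sec:words} introduces the coding of parameters by itineraries, and the shooting problem is solved in Section~\ref{sec:shooting}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:elementary} and~\ref{thm:classical} in Section~\ref{sec:examples}. The proofs of two lemmas are postponed to Appendices~\ref{app:tuning} and~\ref{app:branches}.

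\medskip
\noindent\textbf{Notation.} We write $\D(z,r)$ for the open disc of centre $z$ and radius $r$, and put $\D_r:=\D(0,r)$ and $\D:=\D_1$. If $\Delta=\D(z,r)$, then $t\Delta:=\D(z,tr)$. The letter $C$ denotes large constants that may change from line to line. These, and the constants implicit in $O(\cdot)$ and $\asymp$, may depend on the objects fixed so far, but never on the parameter $a$, the indices $n,N$ or the words under consideration. For a map such as $\Psi_a$, the prime denotes the derivative in the dynamical variable.

\section{Setup and inverse branches of the map $f_a$}\label{sec:setup}

Until the end of Section~\ref{sec:main}, $f$ is as in Theorem~\ref{thm:main}. Fix $a_0\in\C$ and let $\Delta_0:=\D(a_0,1)$.

There is a conformal map $\Phi$ from $\{\Re\zeta>\log R\}$ onto a logarithmic tract such that $f\circ\Phi=\exp$. We have $\Phi(\zeta)\to\infty$ as $\zeta\to\infty$ in $\{\Re\zeta\ge\log R+1\}$. Indeed, a finite limit point can neither belong to the tract nor be a pole, as the tract is simply connected. For $X_0>0$ large and $a\in\Delta_0$, define
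\[
G_a(\zeta):=\log\Phi\bigl(\zeta+\log(1-ae^{-\zeta})\bigr),\quad\text{for }\Re\zeta>X_0,
\]
using a fixed branch of $\log\Phi$, and put $G:=G_{a_0}$. Then $\exp\circ\,G_a$ is univalent and
\[
f_a\circ\exp\circ\,G_a=\exp.
\]
Moreover, $\Re G_a(\zeta)\to+\infty$ as $\zeta\to\infty$. The image of $G_a$ contains no disc of radius greater than $\pi$, so Koebe's $1/4$-Theorem gives
\begin{equation}\label{eq:EL}
|G_a'(\zeta)|\le\frac{4\pi}{\Re\zeta-X_0}.
\end{equation}
On the half-strip $\{\Re\zeta\ge X_0+1,\ |\Im\zeta|\le\pi\}$, it follows that $|G(\zeta)|\le C\log\Re\zeta$. There we also have $|G'(\zeta)|\ge C^{-1}(\Re\zeta)^{-4}$, by integrating the distortion bound $|G''/G'|\le4/(\Re\zeta-X_0)$.

Fix $X\ge\max\{1000,3X_0\}$ so large that, for $\Re\zeta\ge X/2$ and $a\in\Delta_0$,
\[
|G_a'(\zeta)|\le\tfrac1{100},\qquad |G_a(\zeta)-G(\zeta)|\le\tfrac1{100},
\]
and also $|G(\zeta)|\le\sqrt{\Re\zeta}$ if $|\Im\zeta|\le\pi$.

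\begin{lem}\label{lem:step}
For every $\zeta$ with $\Re\zeta\ge X$, there are $j,k\in\Z$ such that the map $T_a:=G_a(\,\cdot+2\pi ij)+2\pi ik$ and the point $\zeta':=T_{a_0}(\zeta)$ satisfy
\[
X\le\Re\zeta'\le\max\{X+1,\sqrt{\Re\zeta}\},\qquad|\Im\zeta'|\le\pi,\qquad|T_{a_0}'(\zeta)|\ge(\Re\zeta)^{-C},
\]
with $C$ independent of $\zeta$. For $a\in\Delta_0$, $T_a$ maps $\D(\zeta,\frac1{100}\Re\zeta)$ into $\D(\zeta',1)$.
\end{lem}

\begin{proof}
Start with $j$ such that $|\Im(\zeta+2\pi ij)|\le\pi$. If $\Re G(\zeta+2\pi ij)\ge X$, keep this $j$ and use the estimates on the half-strip. Otherwise increase $j$ until this inequality first holds. Each increment moves the image by less than $1$, so its real part is then at most $X+1$. In this case $\zeta+2\pi i(j-1)$ lies in the bounded set $\{\Re G<X\}$, and hence $|G'(\zeta+2\pi ij)|\ge1/C$. Choose $k$ to adjust the imaginary part. The last claim holds because $|T_a'|\le20/\Re\zeta$ on the disc, by \eqref{eq:EL}.
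\end{proof}

Let $S_a$ be the map given by Lemma~\ref{lem:step} for $\zeta=X$. It sends $\D(X,20)$ univalently into $\D(X,5)$, so it has a fixed point $P(a)\in\D(X,5)$, with multiplier $\nu=\nu(a)$ satisfying $0<|\nu|\le\frac1{100}$. Its Koenigs function $K_a$, normalised by
\[
K_a\circ S_a=\nu K_a,\qquad K_a(P(a))=0,\qquad K_a'(P(a))=8,
\]
is univalent on $\D(X,20)$ and holomorphic in $a$. Since $K_a(\D(P(a),1))\supseteq\D_2$, the map $L_a:=\exp\circ\,K_a^{-1}$ is univalent on $\D_2$, and
\[
f_a(L_a(\nu u))=L_a(u),\quad\text{for } u\in\D_2.
\]
Thus $p(a):=L_a(0)$ is a repelling fixed point of $f_a$ with multiplier $1/\nu(a)=f'(p(a))$. As $p(a)-f(p(a))=a$, neither $p$ nor $\nu$ is constant.

\begin{dfn}[Branch]
A \textit{branch} over an open set of parameters is a family of maps $g=g_a:\D_2\to\D_{1/10}$, holomorphic in $(a,u)$, such that $f_a^m\circ L_a\circ g=L_a$ for some $m\in\N$.
\end{dfn}

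Branches are univalent, they satisfy $|g'|\le\frac1{10}$ on $\D$, and a composition of branches is a branch. The first example is $g_0(u):=\nu u$. For a second one, use Koebe's theorem to fix $J\in\N$ such that $|\nu^JK_a|<\frac1{10}$ on $\D(X,15)$ for all $a\in\Delta_0$. On this disc we have $f_a^J\circ L_a\circ(\nu^JK_a)=\exp$. Hence
\[
h_a(u):=\nu^JK_a\bigl(K_a^{-1}(u)+2\pi i\bigr)
\]
is a branch over $\Delta_0$, with $m=J$. Since $K_a$ has no zero in the closure of $\D(P(a)+2\pi i,1)$, the map $h_a$ has a bounded logarithm on $\D_2$, and $|h_a|\ge1/C$ for $a\in\frac12\Delta_0$.

The next lemma shows that any point $z$ of large modulus can be reached with an expansion, in logarithmic coordinates, of at most a power of $\log|z|$.

\begin{lem}\label{lem:access}
For every $\zeta$ with $\Re\zeta\ge X$, there are $m\in\N$ and univalent maps $\Theta_a:\D(\zeta,\frac1{100}\Re\zeta)\to\D_{1/10}$, holomorphic in $a\in\Delta_0$, such that $f_a^m\circ L_a\circ\Theta_a=\exp$ and
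\[
|\Theta_a|\ge1/C\quad\text{and}\quad|\Theta_a'|\ge(\Re\zeta)^{-C}\quad\text{on }\D(\zeta,5),\text{ for } a\in\tfrac12\Delta_0,
\]
with $C$ independent of $\zeta$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:step} repeatedly to obtain points $\zeta_0=\zeta,\zeta_1,\dots,\zeta_k$ and maps $T_a^{(1)},\dots,T_a^{(k)}$, stopping at the first $k\ge1$ with $\Re\zeta_k\le X+1$. Then $\D(\zeta_k,1)\subseteq\D(X,5)$, and we can put
\[
\Theta_a:=h_a\circ(\nu^JK_a)\circ T_a^{(k)}\circ\dots\circ T_a^{(1)}.
\]
Only the bound on the derivative needs proof. For $j<k$ we have $\Re\zeta_j\le(\Re\zeta)^{2^{-j}}$, so the product of these numbers is at most $(\Re\zeta)^2$. This gives $|\Theta_{a_0}'(\zeta)|\ge(\Re\zeta)^{-C}$. Harnack's inequality for the positive harmonic function $a\mapsto-\log|\Theta_a'(\zeta)|$ extends the bound to $\frac12\Delta_0$, and Koebe's theorem on $\D(\zeta,10)$ extends it to $\D(\zeta,5)$.
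\end{proof}

\section{Choice of the base parameter}\label{sec:base}

We first rule out persistent relations along the orbit of $a$.

\begin{lem}\label{lem:nonpersistent}
Each $\varphi_n$ is meromorphic and non-constant outside a closed countable set, and $\varphi_{n+1}\not\equiv\varphi_n$. If $\varphi_m(a_1)=p(a_1)$ for some $m$ and some $a_1\in\Delta_0$, then $a_1\in\A(f)$.
\end{lem}

\begin{proof}
We use induction, starting from $\varphi_0(a)=a$. If the first claim holds for $\varphi_n$, then $\varphi_{n+1}=f\circ\varphi_n+a$ is meromorphic after also removing the poles of $\varphi_n$. The complement of a closed countable set is connected. If $\varphi_{n+1}$ were constant or equal to $\varphi_n$, then $a$ would be a function of $\varphi_n(a)$, so $\varphi_n$ would be injective. Closed countable sets are removable for conformal maps, so $\varphi_n$ would be a M\"obius map and $f$ would be rational, which is false.

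In particular, if $\varphi_m(a_1)=p(a_1)$, then $\varphi_m-p$ has a zero of finite order $d$ at $a_1$. The function $\varphi_{m+k}-p$ also vanishes at $a_1$, and its $d$-th Taylor coefficient is $\nu(a_1)^{-k}$ times that of $\varphi_m-p$. This excludes normality near $a_1$.
\end{proof}

\begin{lem}\label{lem:base}
Suppose that $a_0\in\A(f)$. Arbitrarily close to $a_0$ there is a parameter $a_*\in\frac12\Delta_0$ with the following properties.
\begin{enumerate}
\item[(i)] There are $m_*\in\N$ and a function $\Psi_a(z)$, holomorphic for $(a,z)$ near $(a_*,a_*)$, such that $L_a\circ\Psi_a=f_a^{m_*}$, $\Psi_{a_*}'(a_*)\ne0$, and $x(a):=\Psi_a(a)$ has a simple zero at $a_*$.
\item[(ii)] There are branches $g_1,g_2$ over a neighbourhood of $a_*$ such that $g_1''(0)\ne0$, and $b_1:=g_1(0)$ and $b_2:=g_2(0)$ are linearly independent over $\R$.
\end{enumerate}
\end{lem}

\begin{proof}
The points $L_a(0)$, $L_a(h_a(0))$ and $L_a(\nu h_a(0))$ are distinct, depend holomorphically on $a$, and are eventually mapped to $p(a)$. In any small disc around $a_0$, some $\varphi_n(a)$ coincides with one of them for some $a$. This follows from Montel's theorem if all the $\varphi_n$ are holomorphic in the disc. Otherwise, the first one that is not holomorphic has a pole, the next one has an isolated essential singularity there, and we use Picard's theorem. So there are $a_1$ close to $a_0$ and $m\in\N$ with $\varphi_m(a_1)=p(a_1)$.

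By Lemma~\ref{lem:nonpersistent}, $y(a):=L_a^{-1}(\varphi_m(a))$ has a zero of finite order $d$ at $a_1$. By Hurwitz's theorem, for large $j$ the equation
\[
y(a)=\nu(a)^jh_a(0)
\]
has a solution $\alpha_j\ne a_1$ with $|\alpha_j-a_1|^d=O(100^{-j})$. The logarithmic derivative of $y/(\nu^jh_a(0))$ at $\alpha_j$ is $d/(\alpha_j-a_1)+O(j)$, so this solution is simple for large $j$. Since $\nu$ and $\varphi_0,\dots,\varphi_{m-1}$ are non-constant, for large $j$ we also have $(f_a^m)'(a)\ne0$ at $a=\alpha_j$, and $\mu:=1/\nu(\alpha_j)$ lies outside the closed discrete set
\begin{equation}\label{eq:bad}
\{z\in\C:\ 2\Re z\in\Z,\ |z|^2\in\Z\}.
\end{equation}
Fix such a $j$ and put $a_*:=\alpha_j$. Then (i) holds with $m_*:=m+j+J$ and
\[
\Psi_a(z):=h_a^{-1}\bigl(\nu^{-j}L_a^{-1}(f_a^m(z))\bigr).
\]

The conditions in (ii) are open, so we check them at $a=a_*$ and write $h,L$ for $h_a,L_a$. We claim that $h$ is not affine. The relation $L(\mu u)=f_a(L(u))$ extends $L$ to a meromorphic function outside a closed countable subset of $\C$. Suppose that $\mu^Jh(u)=\alpha u+\beta$, where necessarily $\alpha\beta\ne0$. Then $L(\alpha u+\beta)=L(u)$ near $0$, and hence identically. Applying $f_a$ and replacing $u$ by $u/\mu$ gives $L(\alpha u+\mu\beta)=L(u)$. So $(\mu-1)\beta$ is a period of $L$. The periods of $L$ then form a non-trivial discrete group that is mapped into itself by multiplication by $\mu$. If it has rank one, then $\mu\in\Z$. If it has rank two, then the trace $2\Re\mu$ and the determinant $|\mu|^2$ of this multiplication are integers. In both cases $\mu$ lies in the set \eqref{eq:bad}, and the claim follows.

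If $h''(0)\ne0$, let $g_1:=h$. Otherwise let $g_1:=h\circ g_0^k\circ h$, where $k$ is so large that $h''(\nu^kh(0))\ne0$. In both cases $g_1''(0)\ne0$ and $b_1\ne0$.

To find $g_2$, consider the set
\[
\Pi:=\{G_a(P(a)+2\pi ik)+2\pi il:\ k,l\in\Z\},
\]
which contains $P(a)$. As $k$ increases, the real parts tend to $+\infty$ in steps of size less than $1$. So every point of real part at least $X+5$ is within distance $4$ of $\Pi$. Take $\zeta>0$ large and three points of $\Pi$ within distance $4$ of $\zeta$, $\zeta+100$ and $\zeta+100i$. By Koebe's theorem, the map $\Theta_a$ from Lemma~\ref{lem:access} satisfies
\[
\frac{\Theta_a(\zeta+z)-\Theta_a(\zeta)}{\Theta_a'(\zeta)}\to z\quad\text{as }\zeta\to+\infty,
\]
locally uniformly in $z$. Hence the images of the three points are not collinear, and one of them is not on the line $\R b_1$. With the corresponding $k,l$, the branch
\[
g_2(u):=\Theta_a\bigl(G_a(K_a^{-1}(u)+2\pi ik)+2\pi il\bigr)
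\]
has the required property.
\end{proof}

From now on we assume that $a_0\in\A(f)$ and fix such a parameter $a_*$. The branches $g_0,g_1,g_2$ will be used to aim the critical values. The following ones will supply the Hausdorff dimension.

\begin{lem}\label{lem:free}
There are $q\ge2$, $\lambda\in(0,1)$ and branches $g_3,\dots,g_{q+2}$ over a neighbourhood of $a_*$ such that, for $i,i'\in\{3,\dots,q+2\}$ with $i\ne i'$,
\[
|g_i'|\ge\lambda\ \text{ on }\D\qquad\text{and}\qquad\operatorname{dist}(g_i(\D),g_{i'}(\D))\ge\lambda.
\]
If $f$ has order $\rho\in(0,\infty)$ and satisfies \eqref{eq:min}, then they can be chosen with $\log q/\log(1/\lambda)$ greater than any given number less than $2$.
\end{lem}

For the first claim it suffices to take $h_a$ and a high iterate of $g_0$. The second claim is proved in Appendix~\ref{app:branches}.

\section{Definition of the parameters $a(\omega)$}\label{sec:words}

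Fix branches $g_0,\dots,g_{q+2}$ as above. We call $0,\dots,q+2$ \textit{letters}, and $3,\dots,q+2$ \textit{free letters}. For a word $\bw=i_1\dots i_k$, write $|\bw|:=k$ and $g_\bw:=g_{i_1}\circ\dots\circ g_{i_k}$; the dependence on $a$ is understood. The word consisting of $N$ zeros is denoted by $0^N$.

Choose $\Delta=\D(a_*,r)$ so small that the closure of $2\Delta$ lies in $\frac12\Delta_0$ and the following hold for $a$ in a neighbourhood of this closure: the conclusions of Lemmas~\ref{lem:base}(ii) and~\ref{lem:free} are valid, $\Psi_a$ is defined on $\D(a,r)$ with values in $\D$, $\Psi_a'(a)\ne0$, and $|x'(a)-x'(a_*)|\le\frac14|x'(a_*)|$.

Every $g_\bw$ is univalent on $\D_2$. So for $a\in2\Delta$ and $u,u'\in\D$,
\begin{equation}\label{eq:koebe}
\begin{gathered}
C^{-|\bw|}\le|g_\bw'(0)|\le10^{-|\bw|},\qquad g_\bw'(u)=g_\bw'(0)(1+O(|u|)),\\
|g_\bw(u)-g_\bw(u')|\asymp|g_\bw'(0)|\,|u-u'|.
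\end{gathered}
\end{equation}
It follows that if $\bw$ ends with $0^N$, then $g_\bw$ is almost affine:
\begin{equation}\label{eq:affine}
g_\bw'(u)=g_\bw'(0)\bigl(1+O(100^{-N})\bigr),\quad\text{for } u\in\D.
\end{equation}

For an infinite sequence of letters $\omega=i_1i_2\dots$, the limit $\pi_a(\omega):=\lim_{k\to\infty}g_{i_1\dots i_k}(0)$ is holomorphic in $a\in2\Delta$.

\begin{lem}\label{lem:coding}
There is $N_*\in\N$ such that, for every $\omega$ beginning with $0^{N_*}$, the equation $x(a)=\pi_a(\omega)$ has a unique solution $a(\omega)\in\Delta$. This solution lies in $\A(f)$. For two such sequences,
\begin{equation}\label{eq:transfer}
|a(\omega)-a(\omega')|\asymp|\pi_a(\omega)-\pi_a(\omega')|,\quad\text{where } a=a(\omega).
\end{equation}
\end{lem}

\begin{proof}
We have $|\pi_a(\omega)|\le100^{-N_*}$ on $2\Delta$. If $N_*$ is large, then by Cauchy's estimate the derivative of $a\mapsto x(a)-\pi_a(\omega)$ on $\Delta$ is within $\frac12|x'(a_*)|$ of $x'(a_*)$. So these maps are uniformly bi-Lipschitz on $\Delta$, and each has a zero by Rouch\'e's theorem. Evaluating the map for $\omega'$ at $a(\omega)$ and at $a(\omega')$ gives \eqref{eq:transfer}.

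If $\omega$ ends with infinitely many zeros and $a=a(\omega)$, then the orbit of $a$ lands on $p(a)$, so $a\in\A(f)$ by Lemma~\ref{lem:nonpersistent}. By \eqref{eq:transfer}, every $a(\omega)$ is a limit of such parameters.
\end{proof}

For a word $\bu$ beginning with $0^{N_*}$, put $a(\bu):=a(\bu000\dots)$. By \eqref{eq:koebe} and \eqref{eq:transfer},
\begin{equation}\label{eq:window}
|a(\omega)-a(\bu)|\le C\,10^{-|\bu|},\quad\text{if $\omega$ begins with }\bu.
\end{equation}

The next lemma takes the place of the independent motion of critical values in \cite{Bis15,MS18}. Its proof is given in Appendix~\ref{app:tuning}.

\begin{lem}[Derivative Adjustment Lemma]\label{lem:tuning}
For every $s>0$ there is $C_s>0$ with the following property. For each large $N$, there is a holomorphic function $Z_N:2\Delta\to\C\setminus\{0\}$ with $\bigl|\log|Z_N|\bigr|\le C_sN^2$ such that, for all $a\in\Delta$ and $\sigma\in\C$ with $|\sigma|\le s$, some word $\bt$ in the letters $0,1,2$ satisfies
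\[
\left|\frac{g_\bt'(0)}{Z_N(a)e^\sigma}-1\right|\le e^{-2N}
\]
at the parameter $a$. This word begins and ends with $0^N$, and $|\bt|\le C_sN^2$.
\end{lem}

\section{The shooting problem}\label{sec:shooting}

By (A1), there is $\theta\in(1,2)$ such that $\ell_{n+1}\le\theta\ell_n$ for large $n$. With $A$ as in (A3), define
\[
Q:=\frac{3A+5}{2-\theta},\qquad N_n:=\lceil2Q\ell_n\rceil,\qquad D_n:=\D(c_n,|c_n|^{-Q}).
\]
For large $n$, let $\Theta_{n,a}$ be the map from Lemma~\ref{lem:access} for $\zeta=\log c_{n+1}$, and put $y_n(a):=\Theta_{n,a}(\log c_{n+1})$. Thus $L_a(y_n(a))$ is an iterated preimage of $c_{n+1}$, and $1/C\le|y_n|\le\frac1{10}$ on $2\Delta$.

In the coordinate $\Psi_a$, the points $a+v_n$ and $a$ differ by about $\Psi_a'(a)v_n$. We want them to be close to $g_\bw(y_n(a))$ and $g_\bw(0)$, respectively, for one and the same word $\bw$. So we want the quantity
\[
F_n(\bw,a):=\frac{g_\bw'(0)\,y_n(a)}{\Psi_a'(a)\,v_n}
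\]
to be close to $1$.

\begin{lem}\label{lem:shooting}
Let $n_0$ be sufficiently large. To every infinite sequence $\mathbf i$ of free letters we can assign a sequence $\omega=\omega(\mathbf i)$ beginning with $0^{N_*}$, so that the following hold.
\begin{enumerate}
\item[(i)] For each $n\ge n_0$, there is a word $\bw_n$ ending with $0^{N_n}$ such that $\omega$ begins with $\bw_n0^{N_n}$ and
\begin{equation}\label{eq:shoot}
|F_n(\bw_n,a(\omega))-1|\le e^{-N_n}.
\end{equation}
\item[(ii)] If $\mathbf i$ and $\mathbf i'$ first differ in the $(k+1)$-st place, then $\omega(\mathbf i)$ and $\omega(\mathbf i')$ begin with a common word $\bw$ followed by two different free letters. The word $\bw$ contains exactly $k$ free letters, and $|\bw|=k+o(k)$ as $k\to\infty$, uniformly in $\mathbf i,\mathbf i'$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:koebe}, there is $\tau\in(0,1)$ such that $|g_{\bu i}'(0)|\ge\tau|g_\bu'(0)|$ for all words $\bu$, letters $i$ and $a\in\Delta$. We use Lemma~\ref{lem:tuning} with $s:=\pi+\log(2/\tau)$.

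We first check that later letters have almost no effect on earlier choices. Let $N=N_n$, let $\bu$ be a word beginning with $0^{N_*}$ with $|\bu|\ge N$, and let $Y$ be either $Z_N$ or $v_nF_n(\bw,\cdot)$, where $|\bw|\le|\bu|+C_sN^2$. Then $\log|Y|$ is harmonic and $O(|\bu|+N^2)$ on $2\Delta$, so $|Y'/Y|=O(|\bu|+N^2)$ on $\Delta$. By \eqref{eq:window}, for every $\omega$ beginning with $\bu$,
\begin{equation}\label{eq:freeze}
\frac{Y(a(\omega))}{Y(a(\bu))}=1+O\bigl((|\bu|+N^2)10^{-|\bu|}\bigr)=1+O(e^{-2N}).
\end{equation}

We build $\omega$ in stages $n=n_0,n_0+1,\dots$; none of the constants below depends on $n_0$. Stage $n$ starts from a word $\bu_n$ such that
\begin{equation}\label{eq:start}
|\bu_n|\ge N_n\quad\text{and}\quad|g_{\bu_n}'(0)|\ge e^{-CN_n}|v_{n-1}|\ \text{ at } a=a(\bu_n).
\end{equation}
For the first stage take $\bu_{n_0}:=0^{N_{n_0}}$. Write $N=N_n$ and, for words $\bu$ beginning with $\bu_n$, put
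\[
E(\bu):=F_n(\bu,a(\bu))\,Z_N(a(\bu)).
\]
By \eqref{eq:start} and (A2), if $n_0$ is large, then
\[
|E(\bu_n)|\ge e^{-CN^2}|v_{n-1}/v_n|>1.
\]

Append to $\bu_n$ the unused letters of $\mathbf i$, one at a time and in order, and stop at the first word $\bu$ with $|E(\bu)|\le1$. At least one letter is used. Since $|g_\bu'(0)|\le10^{-|\bu|}$, the number of letters used is bounded in terms of $n$ alone. By \eqref{eq:freeze}, each letter multiplies $|E|$ by at least $\tau/2$. Therefore $\tau/2\le|E(\bu)|\le1$, and $E(\bu)=e^{-\sigma}$ with $|\sigma|\le s$.

Let $\bt$ be the word given by Lemma~\ref{lem:tuning} for this $\sigma$ and the parameter $a(\bu)$; if there are several, take the first in a fixed enumeration. Put $\bw_n:=\bu\bt$. As $\bt$ begins with $0^N$, we have $|g_\bt(0)|\le100^{-N}$, and the chain rule and \eqref{eq:koebe} give
\[
F_n(\bw_n,a(\bu))=F_n(\bu,a(\bu))\,g_\bt'(0)\bigl(1+O(100^{-N})\bigr)=1+O(e^{-2N}).
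\]
By \eqref{eq:freeze}, the inequality \eqref{eq:shoot} holds for \emph{every} sequence $\omega$ beginning with $\bw_n$. In particular,
\begin{equation}\label{eq:size}
|g_{\bw_n}'(0)|\asymp|v_n|\quad\text{at } a=a(\bw_n).
\end{equation}
Hence $\bu_{n+1}:=\bw_n0^{N_{n+1}}$ satisfies \eqref{eq:start}. This completes the induction and proves (i).

The first assertions of (ii) are clear from the construction. Suppose that the $(k+1)$-st free letter is used at stage $n+1$. Then $n\to\infty$ uniformly as $k\to\infty$. By (A1) and (A2),
\[
|\bw|-k\le C\sum_{j=n_0}^n\ell_j^2=o\bigl(\log(1/|v_n|)\bigr).
\]
On the other hand, $|\bw|\ge|\bw_n|\ge C^{-1}\log(1/|v_n|)$ by \eqref{eq:koebe} and \eqref{eq:size}. Thus $|\bw|-k=o(|\bw|)$, as required.
\end{proof}

\begin{lem}\label{lem:inclusion}
Let $\omega$ be as in Lemma~\ref{lem:shooting} and $a=a(\omega)$. For every large $n$, there is $m_n\in\N$ such that $f_a^{m_n}$ is holomorphic on $D_n$ and $f_a^{m_n}(D_n)\subseteq D_{n+1}$.
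\end{lem}

\begin{proof}
Write $\bw=\bw_n$, $y=y_n(a)$ and $\eps:=|c_n|^{3A-2Q}$. Then $e^{-N_n}\le\eps$, and $|v_n|\le\eps$ for large $n$ by (A2). Let $z\in D_n$. The function $f-v_n$ has a multiple zero at $c_n$, so (A3) and the Schwarz lemma give
\[
|f(z)-v_n|\le2|c_n|^A|v_n|\,\bigl(|c_n|^{A-Q}\bigr)^2=2\eps|v_n|.
\]
Thus $f_a(z)=a+v_n(1+O(\eps))$. By Taylor's formula and \eqref{eq:shoot},
\[
\Psi_a(f_a(z))=x(a)+\Psi_a'(a)v_n(1+O(\eps))=x(a)+g_\bw'(0)(y+O(\eps)).
\]
Since $\omega$ begins with $\bw0^{N_n}$, we have $x(a)=\pi_a(\omega)=g_\bw(0)+O(\eps|g_\bw'(0)|)$. Since $\bw$ ends with $0^{N_n}$, \eqref{eq:affine} gives $g_\bw(y)=g_\bw(0)+g_\bw'(0)(y+O(\eps))$. Altogether,
\[
\Psi_a(f_a(z))=g_\bw(y)+O(\eps|g_\bw'(0)|).
\]

By Koebe's $1/4$-Theorem, $\Psi_a(f_a(z))=g_\bw(u)$ for some $u=y+O(\eps)$. By the same theorem and Lemma~\ref{lem:access}, $u=\Theta_{n,a}(\zeta)$ for some $\zeta$ with
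\[
|\zeta-\log c_{n+1}|\le C\eps\,\ell_{n+1}^C<1.
\]
So the orbit of $z$ passes successively through $L_a(g_\bw(u))$, $L_a(u)$ and $e^\zeta$, at times that do not depend on $z$. Finally, for large $n$,
\[
|e^\zeta-c_{n+1}|\le\eps|c_{n+1}|^2\le|c_n|^{3A+4-2Q}=|c_n|^{-\theta Q-1}<|c_{n+1}|^{-Q}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

It remains to see that the discs $D_n$ lie in wandering domains, to measure the set of parameters obtained, and to check that there are active parameters to begin with.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ be an open set containing a point $a_0\in\A(f)$, and carry out the construction with $\Delta\subseteq V$. Let $a=a(\omega(\mathbf i))$ and let $n$ be large. By Lemma~\ref{lem:inclusion}, all the iterates of $f_a$ are defined on $D_n$, and the orbit of any $z\in D_n$ visits $D_k$ for every $k>n$. This orbit accumulates at $\infty$, and also at $a$, because $f_a(D_k)\to a$. In particular, $D_n$ contains no periodic point. Since periodic points are dense in the Julia set \cite[Theorem~4]{Ber93}, $D_n$ lies in a Fatou component $U$.

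Suppose that $U$ is eventually periodic, of period $l$, and let $z\in D_n$. The orbit of $z$ is unbounded, so it does not enter a rotation domain. By the classification of periodic components \cite[Theorem~6]{Ber93}, each sequence $(f_a^{kl+j}(z))_k$ converges in the Riemann sphere. Both $a$ and $\infty$ are among the limits, so by continuity some iterate of $a$ is a pole. But $f_a^{m_*}(a)=L_a(\pi_a(\omega))$, and the orbit of this point passes through $L_a(\pi_a(\omega'))$ for each shift $\omega'$ of $\omega$ in turn, so it is defined for all time. This is a contradiction. Thus $U$ is an oscillating wandering domain, and $a\in\W(f)$ by Lemma~\ref{lem:coding}.

Next, let $\mathbf i,\mathbf i'$ first differ in the $(k+1)$-st place, and let $a,a'$ be the corresponding parameters. With $\bw$ as in Lemma~\ref{lem:shooting}(ii), it follows from \eqref{eq:transfer}, \eqref{eq:koebe} and Lemma~\ref{lem:free} that
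\[
|a-a'|\ge C^{-1}\lambda\,|g_\bw'(0)|\ge C^{-1}\lambda^{k+1}C^{-(|\bw|-k)}=\lambda^{k+o(k)}.
\]
Push forward the uniform Bernoulli measure by the continuous map $\mathbf i\mapsto a(\omega(\mathbf i))$. For any $\beta>1$ and all large $k$, a set of diameter at most $\lambda^{\beta k}$ then has measure at most $q^{-k}$. Letting $\beta\to1$ in the mass distribution principle, we obtain
\[
\dim_H(\W(f)\cap V)\ge\frac{\log q}{\log(1/\lambda)}.
\]
Both claims about the dimension now follow from Lemma~\ref{lem:free}.

Finally, suppose that $\A(f)=\emptyset$, so that the $\varphi_k$ are entire and form a normal family in $\C$. Take $n$ large and $r_n:=|c_n|^{-A}$. By (A2) and (A3), if $|a-c_n|<r_n/2$, then $f_a$ maps $\D(c_n,r_n)$ into $\D(c_n,\frac34r_n)$, so $\varphi_k(a)$ converges to a fixed point of $f_a$. By Vitali's theorem, $\varphi_k$ converges in $\C$ to an entire function $\varphi$ with $\varphi(a)-f(\varphi(a))=a$. Then $\varphi$ is injective, hence affine, and so $f$ is affine. This contradiction completes the proof.
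\end{proof}

\section{Application to classical functions}\label{sec:examples}

For real entire functions of finite order, admissible sequences can be found from the behaviour on the real line.

\begin{lem}\label{lem:real}
Let $f$ be a real entire function of finite order that has a zero in $[x,2x]$ for every large $x$. Suppose that, for some $\alpha>0$,
\[
M(x):=\sup_{t\ge x}|f(t)|=\exp\bigl(-x^{\alpha+o(1)}\bigr)\quad\text{as } x\to+\infty.
\]
Then $f$ has an admissible sequence.
\end{lem}

\begin{proof}
Choose positive zeros $\gamma_n$ with $\log\gamma_n\sim(3/2)^n$, and let $c_n>\gamma_n$ be a point where $|f|$ attains its maximum on $[\gamma_n,\infty)$. Then $f'(c_n)=0$ and $|v_n|=M(c_n)=M(\gamma_n)$. It follows that $\ell_n\sim(3/2)^n$ and $\log(1/|v_n|)=c_n^{\alpha+o(1)}$. After discarding finitely many terms, this gives (A1) and (A2).

The subharmonic function $\log|f/v_n|$ is at most $0$ on $[c_n,c_n+1]$, and at most $c_n^C$ on $\D(c_n,1)$ since $f$ has finite order. In the disc slit along this radius, the harmonic measure of the boundary circle at $z$ is at most $2|z-c_n|^{1/2}$. Hence $|f|\le e^2|v_n|$ on $\D(c_n,c_n^{-2C})$, which gives (A3).
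\end{proof}

By the Denjoy-Carleman-Ahlfors Theorem, an entire function of finite order has finitely many asymptotic values. So it belongs to $\B$ as soon as its critical values are bounded.

\begin{proof}[Proof of Theorem~\ref{thm:elementary}]
Let $f(z)=e^{-z^2}\sin\pi z$, which has order $2$. The imaginary part of $f'/f=-2z+\pi\cot\pi z$ has the opposite sign to $\Im z$, and $(f'/f)'<0$ on $\R\setminus\Z$. So the critical points are real and simple, and $f\in\B$. Lemma~\ref{lem:real} applies with $\alpha=2$, and \eqref{eq:min} holds because $|f(r)|\le e^{-r^2}$. Finally, $\varphi_n(0)=0$ and $\varphi_n'(0)=1+\pi+\dots+\pi^n$, so $0\in\A(f)$. The result follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
We check the hypotheses of Theorem~\ref{thm:main} in each case.

\smallskip
\textit{The function $\xi$.} Recall that $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)$. The function $\Xi(z):=\xi(\frac12+iz)$ is real, even and entire of order $1$, and its zeros lie in the strip $|\Im z|\le\frac12$. By the Hadamard factorisation and the Gauss-Lucas theorem, so do its critical points. In this strip, Stirling's formula and the polynomial growth of the zeta function give $\Xi(z)=O(|z|^Ce^{-\pi|z|/4})$ as $z\to\infty$. Hence $\xi\in\B$ and \eqref{eq:min} holds.

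Since $\Xi$ has order $1$, for each $\eps>0$ we have $\log|\Xi(z)|\ge-|z|^{1+\eps}$ outside a family of discs with a finite sum of radii. So $M(x)=\exp(-x^{1+o(1)})$ for $\Xi$. By a theorem of Hardy and Littlewood, $\Xi$ has a zero in $[x,2x]$ for all large $x$ (see \cite[Chapter~X]{Tit86}). Thus $\Xi$ has an admissible sequence by Lemma~\ref{lem:real}, and the change of variable $s=\frac12+iz$ turns it into one for $\xi$.

\smallskip
\textit{The function $\Gamma$.} The zeros of $\Gamma'/\Gamma$ are real. One is positive, and for each $k\in\N$ there is exactly one, say $c$, in $(-k,-k+1)$, at which $|\Gamma|$ is least on this interval. For $k\ge2$, the formula $\Gamma(z)\Gamma(1-z)\sin\pi z=\pi$ and comparison with the midpoint of the interval give
\[
\frac{\pi}{k!}\le|\Gamma(c)|\le\frac{\pi}{(k-1)!},\qquad\text{and hence}\qquad|\sin\pi c|\ge\frac1k.
\]
For large $k$ and $z\in\D(c,k^{-2})$, we have $|\sin\pi z|\ge\frac12|\sin\pi c|$ and $|\Gamma(1-z)|\ge\frac12\Gamma(1-c)$, so $|\Gamma(z)|\le4|\Gamma(c)|$. The critical points with $k=2^n$ therefore form an admissible sequence. Moreover, $\Gamma$ has order $1$, and \eqref{eq:min} holds as $|\Gamma(ir)|^2=\pi/(r\sinh\pi r)$.

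The critical values of $\Gamma$ are bounded, and the entire function $1/\Gamma$ has finitely many asymptotic values. So for large $R$, the function $\Gamma$ is a covering from each component of $\{R<|\Gamma|<\infty\}$ onto $\{R<|w|<\infty\}$. A component of finite degree is a punctured neighbourhood of a pole, and in it $\Gamma$ tends to $\infty$ only at this pole. Hence the component that contains all large positive numbers is a logarithmic tract.

\smallskip
\textit{The function \eqref{eq:half}.} The product has order $1/2$ and positive zeros, so its critical points are positive. Let $x=t^4$ with $t>0$ large, and let $k$ be the integer nearest to $t$. Then
\[
|\sin\pi t^2|\le\pi|t^2-k^2|\le\pi(2t+1)|t-k|\quad\text{and}\quad|\sin\pi t|\ge2|t-k|.
\]
So $|f(x)|\le Cte^{-\pi t}$, and $f\in\B$. When $t^2\in\Z+\frac12$ we have $|f(x)|\ge e^{-\pi t}$. Thus Lemma~\ref{lem:real} applies with $\alpha=\frac14$.
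\end{proof}

\appendix

\section{Proof of the Derivative Adjustment Lemma}\label{app:tuning}

The idea is that moving a letter inside a long run of zeros changes the derivative by a factor close to $1$. The logarithms of these factors come in every size and in two independent directions, so they can serve as the base of a digit expansion.

\begin{proof}[Proof of Lemma~\ref{lem:tuning}]
In this proof the constants may depend on $s$. Put $\kappa:=g_1''(0)/g_1'(0)\ne0$. For $i\in\{1,2\}$ and $j\in\N$, define
\[
e_{i,j}:=\log\frac{g_1'(\nu^jb_i)}{g_1'(0)}=\kappa\nu^jb_i\bigl(1+O(|\nu|^j)\bigr),
\]
using the logarithm of $g_1'/g_1'(0)$ that vanishes at $0$. These are holomorphic functions of $a\in2\Delta$.

Since $b_1,b_2$ are linearly independent over $\R$, uniformly in $a$, there is $j_0$ such that for $j\ge j_0$ every $z\in\C$ can be written as $t_1e_{1,j}+t_2e_{2,j}$ with $t_i\in\R$ and $|t_i|\le C|z||\nu|^{-j}$. Rounding $t_1,t_2$ to integers leaves a remainder of size $O(|\nu|^j)$. Apply this to $z=\sigma$ with $j=j_0$, then to the remainder with $j=j_0+1$, and so on. As $|\nu|$ is bounded below, we obtain
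\begin{equation}\label{eq:digits}
\sigma=\sum_{i=1}^2\sum_{j=j_0}^Nd_{i,j}e_{i,j}+O(100^{-N}),\qquad d_{i,j}\in\Z,\quad|d_{i,j}|\le d,
\end{equation}
where the integer $d$ does not depend on $a$, $\sigma$ or $N$.

For $j_0\le j\le N$, consider the word $\bt_{i,j}:=1\,0^j\,i\,0^{2N-j}$. It ends with $0^N$, and
\[
g_{\bt_{i,j}}'(0)=g_1'(\nu^jb_i)\,\nu^j\,g_i'(0)\,\nu^{2N-j}=\beta_i\exp(e_{i,j}),\quad\text{where }\beta_i:=g_1'(0)g_i'(0)\nu^{2N}.
\]
Let $\bt$ consist of $0^N$ followed, for each pair $(i,j)$, by $d+d_{i,j}$ copies of $\bt_{i,j}$ and $d-d_{i,j}$ copies of $\bt_{i,N}$. There are at most $4dN$ such blocks, so $|\bt|=O(N^2)$. Define
\[
Z_N:=\nu^N\prod_{i=1}^2\prod_{j=j_0}^N\beta_i^{2d}\exp(d\,e_{i,j}).
\]
This function does not depend on $\sigma$, and $\log|Z_N|=O(N^2)$ on $2\Delta$.

When we compute $g_\bt'(0)$ by the chain rule, \eqref{eq:affine} allows us to replace the derivative of each block by its value at $0$, with a relative error $O(100^{-N})$. Since $e_{i,N}=O(100^{-N})$, it follows from \eqref{eq:digits} that
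\[
g_\bt'(0)=Z_N\exp\Bigl(\sum_{i,j}d_{i,j}e_{i,j}+O(N100^{-N})\Bigr)=Z_Ne^\sigma\bigl(1+O(N100^{-N})\bigr).
\]
The error is less than $e^{-2N}$ for large $N$.
\end{proof}

\section{Construction of many inverse branches}\label{app:branches}

Here we prove the second claim of Lemma~\ref{lem:free}. We find about $R^{2\rho}$ discs of radius about $R^{1-\rho}$, at distance about $R$ from the origin, on which $f$ is very small. The map $f_a$ sends them close to $a$, and from there they follow the orbit of $a$ back to a neighbourhood of $p(a)$.

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Fix $0<\eps<\rho/20$ and let $R$ be large; the constants below do not depend on $R$. Let $z_j$ be the zeros and poles of $f$ in $\D_{8R}$, listed with multiplicity. There are at most $R^{\rho+\eps}$ of them. Differentiating the Poisson-Jensen formula in this disc gives
\[
\left|\frac{f'(z)}{f(z)}\right|\le H(z):=R^{\rho-1+\eps}+\sum_j\frac{2}{|z-z_j|},\quad\text{for }|z|\le3R.
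\]
Each function $1/|z-z_j|$ has norm $O(R^{1/3})$ in $L^{3/2}(\D_{2R})$, so
\begin{equation}\label{eq:norm}
\|H\|_{L^{3/2}(\D_{2R})}\le CR^{\rho+1/3+\eps}.
\end{equation}

Let $\Omega:=\{z:R<|z|<2R,\ \log|f(z)|<-R^{\rho-\eps}\}$. Each circle $|z|=r$ with $R<r<2R$ contains a point where $\log|f|\le-2R^{\rho-\eps}$, by \eqref{eq:min}, and a point of the tract where $\log|f|\ge0$. Integrating first over these circles, we obtain
\begin{equation}\label{eq:mass}
\iint_\Omega|f'/f|\,dx\,dy\ge R^{\rho+1-\eps}.
\end{equation}
Put $t:=R^{1-\rho+3\eps}$. We remove three subsets from $\Omega$ and estimate their contributions to this integral.
\begin{itemize}
\item The points where $|f'/f|<R^{\rho-1-2\eps}$ contribute $O(R^{\rho+1-2\eps})$.
\item The points where $H>R^{\rho-1+6\eps}$ contribute at most
\[
R^{-(\rho-1+6\eps)/2}\iint_{\D_{2R}}H^{3/2}\,dx\,dy=O(R^{\rho+1-3\eps/2}).
\]
\item The points within distance $2t$ of some $z_j$ form a set of area $O(R^{2-\rho+7\eps})$. By H\"older's inequality and \eqref{eq:norm}, they contribute $O(R^{\rho+1-\rho/3+10\eps/3})$.
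\end{itemize}
All three are negligible compared with \eqref{eq:mass}. On the remaining set $|f'/f|\le R^{\rho-1+6\eps}$, so this set has area at least $\frac12R^{2-7\eps}$. It therefore contains $q\ge R^{2\rho-14\eps}$ points at mutual distances at least $3t$. Let $B_3,\dots,B_{q+2}$ be the discs of radius $t$ centred at these points.

The function $f$ has no zeros or poles in $B_k$, and $H$ is at most twice its value at the centre. So on $B_k$ we have
\[
|f'/f|\le2R^{\rho-1+6\eps}\quad\text{and}\quad\log|f|\le-R^{\rho-\eps}+2R^{9\eps}\le-\tfrac12R^{\rho-\eps}.
\]
At the centre, $t|f'/f|\ge R^\eps$. By Bloch's theorem applied to $\log f$, there are a disc $Y_k\subseteq\{\Re\zeta\le-\frac12R^{\rho-\eps}\}$ of radius $R^\eps/C$ and a univalent map $\psi_k:Y_k\to B_k$ such that
\[
f\circ\psi_k=\exp\quad\text{and}\quad|\psi_k'|\ge\tfrac12R^{1-\rho-6\eps}.
\]

Now take $a=a_*$. The map $\chi_a:=\Psi_a^{-1}-a$ is univalent near $0$ and fixes $0$. For large $j$ and $l\in\Z$, consider on $\D_2$ the maps
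\[
\eta_{j,l}:=\log\chi_a(\nu^jh_a)+2\pi il=j\log\nu+2\pi il+\log h_a+\log\chi_a'(0)+o(1),
\]
where $o(1)\to0$ uniformly as $j\to\infty$. They satisfy $|\eta_{j,l}'|\ge1/C$ on $\D$, and their images are within a bounded distance of the points $j\log\nu+2\pi il$. These points form a lattice, and $\Re\log\nu<0$. So for large $R$, each $Y_k$ compactly contains the image of some $\eta_{j,l}$ with $j$ large.

Let $\Theta_a$ be the map from Lemma~\ref{lem:access} for $\zeta=\log R$. Since $t/R\to0$, a branch of the logarithm maps $B_k$ into $\D(\log R,5)$. Define
\[
g_k:=\Theta_a\circ\log\circ\,\psi_k\circ\eta_{j,l}.
\]
The orbit of $L_a(g_k(u))$ passes successively through
\[
\psi_k(\eta_{j,l}(u)),\qquad\Psi_a^{-1}(\nu^jh_a(u)),\qquad L_a(\nu^jh_a(u)),\qquad L_a(u).
\]
Since $h_a$ is bounded away from $0$, the map $\eta_{j,l}$ remains defined for $a$ near $a_*$ and varies holomorphically, uniformly on $\D_2$. So $g_k$ is a branch over a neighbourhood of $a_*$. By the chain rule,
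\[
|g_k'|\ge C^{-1}(\log R)^{-C}R^{-1}R^{1-\rho-6\eps}\quad\text{on }\D.
\]
The sets $\log B_k$ are at mutual distances at least $t/(CR)$. By Koebe's theorem, their images under $\Theta_a$ are at mutual distances at least $C^{-1}(\log R)^{-C}R^{-\rho+3\eps}$. Thus we may take $\lambda:=R^{-\rho-7\eps}$, and
\[
\frac{\log q}{\log(1/\lambda)}\ge\frac{2\rho-14\eps}{\rho+7\eps}.
\]
The right hand side tends to $2$ as $\eps\to0$.
\end{proof}

\end{document}
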